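\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Fix}{Fix}

\title{The veins of the Mandelbrot set are quasiarcs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every vein of the Mandelbrot set is the image of a real segment under a quasiconformal homeomorphism of the plane, and that every non-degenerate continuum in the Mandelbrot set through a non-real Misiurewicz point has Hausdorff dimension greater than one. Thus a vein is either a real segment followed by finitely many internal rays, or an arc of dimension strictly between one and two.
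\end{abstract}

\maketitle

Let $f_c(z):=z^2+c$, and let $\M$ be the \emph{Mandelbrot set}, which consists of the parameters $c$ such that $0$ has bounded orbit under $f_c$. Douady's magic formula, and its extension by Epstein and Tiozzo \cite{ET}, compare other parts of $\M$ with the real axis at the level of external angles. This paper carries out the comparison in the parameter plane itself.

Call an arc in $\M$ \emph{regular} if its intersection with the closure of each hyperbolic component lies in the union of two closed internal rays. The following is due to Kahn and Riedl (see \cite[Theorem 5.6, Corollary 5.7]{S2}, \cite{Ri} and \cite[Section 7]{So}).

\begin{theorem}[Kahn, Riedl] \label{T:veins}
Every postcritically finite parameter $c \neq 0$ is joined to $0$ by a unique regular arc $V_c$, and hyperbolic parameters are dense in $V_c$.
\end{theorem}

The arc $V_c$ is the \emph{vein} of $c$. Theorem \ref{T:veins} is topological, and gives no control on the shape of $V_c$. Our first result provides such control.

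\begin{theorem} \label{T:quasi}
Every vein is a quasiarc: there is a quasiconformal homeomorphism of $\C$ which maps it onto a real segment.
\end{theorem}

The second result shows that quasiconformality cannot be improved to smoothness, even if one is free to choose another path.

\begin{theorem} \label{T:dim}
Let $m$ be a non-real Misiurewicz parameter. Then every continuum $X \subset \M$ with $m \in X$ and $X \neq \{m\}$ has Hausdorff dimension greater than $1$. In particular, no rectifiable arc in $\M$ passes through $m$.
\end{theorem}

\begin{corollary} \label{C:dichotomy}
Either a vein consists of a real segment followed by finitely many internal rays, or its Hausdorff dimension lies strictly between $1$ and $2$.
\end{corollary}

For example, consider the vein whose tip has angle $1/4$. It follows internal rays to the center of the rabbit component, and then the tuned real axis up to the Misiurewicz point with angles $9/56$, $11/56$, $15/56$. There it turns into the subwake $(11/56,15/56)$, which contains the kokopelli component. The whole arc is a quasiarc, and every subarc which reaches that Misiurewicz point has dimension greater than $1$. The vein of the rabbit center, on the other hand, is piecewise analytic.

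\smallskip
The proof of Theorem \ref{T:quasi} has three steps. In Section \ref{S:frames} we attach invariant trees, called frames, to portions of veins. In Section \ref{S:reflection} we construct a quasiconformal reflection in such a tree, compatible with a first return map. In Section \ref{S:def} we show that this reflection induces an antiholomorphic involution of a Riemann surface, and that the vein lies in the preimage of its fixed curve under a quasiregular map. Theorem \ref{T:dim} and the corollary are proved in Section \ref{S:dim}.

The closest earlier result is Lyubich's theorem that small copies of $\M$ are quasiconformal copies, away from satellite roots \cite{Ly}. It covers the tuned real axes one at a time, whereas a vein usually crosses infinitely many maximal small copies. Branner and Douady \cite{BD} constructed the vein of the example as a homeomorphic image of a real interval. Tiozzo \cite{Ti} and Jung \cite{Ju} studied the dimension of the set of \emph{angles} landing on a vein, which is a different quantity from ours.

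Several of our tools are borrowed. The surface in Section \ref{S:def} is an analogue of Epstein's deformation space \cite{Ep}, and the use of holonomy follows \cite{Ly}. The invariant sectors come from \cite{BD}, and pseudocenters from \cite{ET}. Section \ref{S:dim} adapts Bowen's dichotomy for quasicircles \cite{Bo}, Eremenko's approach to invariant analytic curves \cite{Er}, and Shishikura's transfer of dimension to the parameter plane \cite{Sh}.

\section{Combinatorics of veins} \label{S:frames}

\subsection{Rays, wakes and holomorphic motions}

Let $K_c$ be the filled Julia set of $f_c$, and $\phi_c$ its B\"ottcher map. If $\phi_c(z)=e^{2\pi(y+ix)}$, we call $x$ the \emph{angle} and $y$ the \emph{height} of $z$; the map $f_c$ doubles both. A parameter $c$ has the coordinates of the critical value of $f_c$. Points of $K_c$ and of $\M$ have height $0$.

The rays landing at a Misiurewicz point cut the plane into sectors, and those which do not contain $0$ are its \emph{subwakes}. The subwakes of the center of a hyperbolic component are the wakes of its satellites. For postcritically finite $w,c$ we write $w \prec c$ if $c$ lies in a subwake of $w$. In this case $V_c$ passes through $w$, so $V_w \subset V_c$. We use the following known facts.

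\begin{itemize}
\item[(F1)] The angles of a Misiurewicz parameter $m$ are those of the critical value of $f_m$. Two preperiodic parameter rays land together and separate $m$ from $0$ if and only if the corresponding rays of $f_m$ are a \emph{characteristic pair}: they land together, and separate the critical value from $0$ and from the forward images of the pair \cite[Section 2]{S1}.
\item[(F2)] If $c \neq c'$ are postcritically finite, then $c \prec c'$, or $c' \prec c$, or they lie in distinct subwakes of a third postcritically finite parameter \cite[Theorem 2.2]{S1}.
\item[(F3)] A Misiurewicz point is separated from any other point of $\M$ by a curve made of two rational parameter rays, which either land together or are joined through a hyperbolic component \cite{S1}.
\item[(F4)] The tuning map from $\M$ onto a satellite copy extends quasiconformally near every point other than the root (\cite{Ly}; see also \cite{LP}).
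\item[(F5)] A holomorphic motion $h_c$ over a disk extends to a motion of $\C$ by quasiconformal maps \cite{Sl}. If $u$ is holomorphic, then $c \mapsto h_c^{-1}(u(c))$ is locally quasiregular or constant, and its dilatation at $c$ is bounded by that of $h_c$ \cite{BH}.
\item[(F6)] A homeomorphism which is quasiconformal on an open set, and agrees elsewhere with a quasiconformal homeomorphism, is quasiconformal. Off the open set, the two Beltrami coefficients agree almost everywhere \cite{DH}.
\end{itemize}

Recall also that quasiarcs are the arcs of bounded turning, so being a quasiarc is a local property of a compact arc.

\subsection{Hubbard trees} \label{S:trees}

Fix a Misiurewicz parameter $m$. Write $f=f_m$, $K=K_m$, and $v=f(0)$. The set $K$ is a dendrite of zero area, and the components of $K \setminus \{z\}$ are the \emph{branches} at $z$. They correspond to the intervals between consecutive angles of $z$. Since $f$ is subhyperbolic, the homeomorphic pullbacks by $f^n$ of a given arc or closed Jordan domain have diameters tending uniformly to $0$.

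Let $T_0$ be the Hubbard tree, with the critical orbit and the branch points as vertices. Its endpoints are postcritical, $v$ is one of them, and $0$ has valence two. A \emph{cylinder} of level $n$ is an arc in an edge which $f^n$ maps homeomorphically onto an edge. A \emph{class} is a minimal non-empty set of edges whose union is forward invariant, and edges in a class are called \emph{essential}.

Since cylinders shrink, every arc in $T_0$ contains cylinders mapping onto all the edges of some class. Pulling back two disjoint cylinders into one another, we obtain:
\begin{itemize}
\item[$(*)$] every subarc of an essential edge $e$ contains two disjoint cylinders of the same level which map onto $e$.
\end{itemize}
So essential edges contain infinitely many periodic points. Fix a finite union $\mathcal{O}$ of cycles which meets every essential edge and avoids the critical orbit. Its iterated preimages are dense in $T_0$, and their orbits avoid $0$ and $v$.

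\subsection{Frames}

\begin{definition}
A \emph{frame} for $m$ is a finite tree $T$ with $T_0 \subset T \subset K$ and $f(T) \subset T$, together with a finite set $P \subset T$ of vertices containing its endpoints and branch points, such that:
\begin{enumerate}
\item $f(P) \subset P$ and $0 \notin P$;
\item there is an edge $[a,b]$ with $v \in (a,b]$, where $a$ is not periodic and $b$ is an endpoint of $T$ which is not in $f(P)$;
\item the ends of the edge $e_0$ containing $0$ are the preimages $\pm a'$ of $a$.
\end{enumerate}
\end{definition}

As $a$ is not fixed, $e_0 \neq [a,b]$. The branch at $a$ containing $b$ meets $T$ in $(a,b]$, so it contains neither $0$ nor any point of $f(P)$. Let $I=(a^-,a^+)$ be its interval of angles. Then $a^\pm$ is a characteristic pair, and the parameter rays $a^\pm$ land at a Misiurewicz point $m_a \prec m$.

Let $(a^-,b^-)$ and $(b^+,a^+)$ be the intervals of angles landing between $a$ and $b$, and let $m_b$ be the landing point of the parameter ray $b^-$. If $b=v$, then $m_b=m$. Otherwise $m_b$ lies in the subwake of $m$ which corresponds to the branch at $v$ containing $b$. The main step towards Theorem \ref{T:quasi} is the following.

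\begin{proposition} \label{P:frame}
For every frame, the part of $V_{m_b}$ between $m_a$ and $m_b$ is a quasiarc near each of its points other than $m_a$.
\end{proposition}

To apply it we need enough frames. As in \cite{ET}, the \emph{complexity} of a dyadic angle $p/2^k$, with $p$ odd, is $k$, and the \emph{pseudocenter} of an interval is its dyadic angle of least complexity. We write $c_\theta$ for the landing point of a dyadic parameter ray $\theta$. No other ray lands there.

\begin{lemma} \label{L:frames}
\begin{enumerate}
\item If $\theta$ is the pseudocenter of a subwake of a Misiurewicz point $m_0$, then $c_\theta$ has a frame with $b=v$ and $m_a=m_0$.
\item Every Misiurewicz parameter has frames with $b=v$, and frames with $b$ in any given branch at $v$ not containing $0$. Keeping $T$ and $b$ fixed, one can take $a$ arbitrarily close to $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
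Suppose that conditions (1) and (2) of the definition hold, and that $a$ separates $v$ from $0$. The two halves of the edge through $0$ map onto arcs from $v$ to $f(P)$, and these arcs contain $a$. So we may add $\pm a'$ to $P$ and obtain (3). Note also that branch points of $T$ other than $0$ map to branch points.

(1) Let $(\theta^-,\theta^+)$ be the interval of the subwake. By (F1), the rays $\theta^\pm$ for $m=c_\theta$ are a characteristic pair, landing at a non-periodic point $a \in T_0$. No ray between them lands at $a$, since by (F1) the corresponding parameter ray would land at $m_0$. So $(\theta^-,\theta^+)$ is the interval of one branch at $a$. For $n \geq 1$ the only angle of $f^n(v)$ is $2^n\theta$, which has smaller complexity than $\theta$. Hence this branch meets $T_0$ in the arc $(a,v]$, and it contains no iterate of $a$. The angles $\theta^\pm$ are not dyadic, so $a$ is not precritical. Take $T=T_0$, and let $P$ consist of the postcritical points, the branch points and the orbit of $a$.

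(2) If $b=v$, take $T=T_0$. Otherwise let $B_0$ be the given branch, which is disjoint from $T_0$. As long as $B_j$ is disjoint from $T_0$, the map $f$ sends it homeomorphically onto a branch $B_{j+1}$ at $f^{j+1}(v)$, doubling the length of its interval. So there is a first $k$ such that $B_k$ meets $T_0$. Choose $b \in B_0$ such that $f^k(b)$ is an iterated preimage of $\mathcal{O}$ in $T_0$, and set
$$T:=T_0 \cup \bigcup_{0 \leq j<k} f^j([v,b]).$$
This tree is forward invariant. The added arcs hang from postcritical points, and only $[v,b]$ hangs from $v$.

In both cases let $P_0$ consist of the branch points of $T$ and the orbits of $b$ and $f(v)$. Choose an iterated preimage $a_0 \in T_0$ of $\mathcal{O}$ so close to $v$ that $[a_0,v)$ avoids $P_0 \cup \mathcal{O} \cup \{0\}$. Let $a$ be the point of the orbit of $a_0$ in $[a_0,v)$ which is nearest to $v$. It is not periodic, as $a \notin \mathcal{O}$. Add its orbit to $P_0$.
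\end{proof}

\section{Reflection in a tree} \label{S:reflection}

From now on, until the proof of Proposition \ref{P:frame} is complete, we fix a frame.

\subsection{Lenses}

The \emph{trapezoid} of height $y_0$ over an interval $(s,t)$ is the set $\{0<y<y_0,\ s+y<x<t-y\}$. Its \emph{roof} consists of its top and its two slanted sides. The slanted sides stay at bounded hyperbolic distance from the rays $s$ and $t$, so they land at the same points. If $\theta \notin I$, the lines $x=\theta$ and $x=\theta \pm y$ miss every trapezoid over $I$. This applies to the angles of all points of $f(P)$.

Fix $\eta>0$ small compared with all the intervals of angles cut out by $P$. Let $A$ be the Jordan domain bounded by $a$ and the roof of height $\eta$ over $I$. The angles landing between the ends $p,q$ of an edge $e$ form two intervals. The \emph{lens} $L_e$ is the Jordan domain bounded by the roofs of height $\eta/2$ over them and by the \emph{tips} $p,q$. These lenses are disjoint, only $L_{[a,b]}$ meets $A$, and $L_{e_0}=f^{-1}(A)$.

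If $e \neq e_0$, then $f$ maps $e$ homeomorphically onto a chain of edges. None of them is $[a,b]$, since $b \notin f(P)$. Their lenses therefore pull back conformally to a chain of lenses in $L_e$, with roofs of height $\eta/4$, which we call the \emph{children} of $L_e$. Consecutive children meet only at a tip. The two extreme children share a tip with $L_e$, together with the slanted sides at that tip. Removing the closed children from $L_e$ leaves two Jordan domains, its \emph{margins}.

Starting from $L_{[a,b]}$, of depth $0$, we now define a nested family of lenses in $A$. A lens $L$ of depth $n$ is mapped conformally by $f^n$ onto some $L_e$. If $e=e_0$, we call $L$ \emph{terminal}. Otherwise, the children and margins of $L$ are the pullbacks of those of $L_e$, and the children have depth $n+1$. The letter $W$ always denotes a terminal lens. If $W$ has depth $n$, then
$$G:=f^{n+1} : W \to A$$
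is a double cover branched over $v$, and it is the first return of $W$ to $A$. Set $Z:=A \setminus \bigcup W$.

Finally, the segment $R:=\{x=b^-,\ 0<y<\eta\}$ cuts $A \setminus \overline{L}_{[a,b]}$ into two Jordan domains, the margins of $A$. Every point of $Z$ lies in the closure of a margin or in an infinite nest of lenses. Such a nest shrinks to a point of $K$.

\begin{lemma} \label{L:reflection}
There is an orientation reversing quasiconformal homeomorphism $r$ of $A$ with the following properties.
\begin{enumerate}
\item It preserves each lens and exchanges its two roofs. It exchanges the two margins of $A$ and of each non-terminal lens.
\item It is an involution on $Z \cup \partial A$, and $G \circ r=r \circ G$ on each $\partial W$.
\item It fixes $R$ pointwise. Its other fixed points in $Z$ belong to $K$ and are limits of points on roofs of lenses.
\end{enumerate}
\end{lemma}

\begin{proof}
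We first define $r$ on curves, always preserving heights and piecewise affine in the coordinates $(x,y)$. On $\partial A$ take an involution which exchanges the slanted sides and fixes the upper end of $R$. On $R$ take the identity. On $\partial L_{e_0}$ take the lift of $r|_{\partial A}$ which fixes the tips. On every other $\partial L_e$ take an involution which fixes the tips and exchanges the roofs. On the boundaries of children, define $r$ by pullback. The definitions agree on shared slanted sides, because heights are preserved.

We claim that these boundary values extend quasiconformally from each margin to its partner, and from each $L_e$ to itself. The boundaries in question are piecewise analytic with non-zero angles, except at finitely many tips. A tip $p$ is preperiodic and not precritical. So it is a repelling fixed point of a local map $\tau=f^{-k}\circ f^l\circ f^k$, which preserves all the vertical and slanted lines landing at $p$ and multiplies heights by $2^l$. Near $p$, our two domains are $\tau$-invariant sectors, and the boundary map commutes with $\tau$. The quotients of these sectors by $\tau$ are annuli with analytic boundary. A diffeomorphism between them, with the given boundary values and the appropriate twisting, lifts to a quasiconformal extension near $p$. What remains is an extension between piecewise smooth domains without cusps, so the claim holds.

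For each pair of margins, use the extension on one and its inverse on the other. Let $r_0$ denote the extensions to the lenses $L_e$. On $L_e$ with $e \neq e_0$, let $r_{n+1}$ be the chosen map on the margins and the lift of $r_n$ on the children. On $L_{e_0}$ let $r_{n+1}=r_0$. Analytic arcs and points are removable, so the $r_n$ are uniformly quasiconformal. A limit of $r_n$ on $L_{[a,b]}$, together with the map on the margins of $A$, defines $r$. It preserves all lenses, so it fixes the point in each infinite nest. Its only fixed points on the closures of margins are tips and points of $\overline{R}$. This gives (1)--(3).
\end{proof}

\subsection{The terminal lenses leave room}

Let $Q(D)$ be the Banach space of integrable holomorphic quadratic differentials on a domain $D$.

\begin{lemma} \label{L:thick}
For every quasiconformal homeomorphism $\psi:A \to D$ there is $\kappa<1$ such that
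$$\int_{\psi(\bigcup W)}|q| \leq \kappa \int_D |q| \qquad \text{for all } q \in Q(D).$$
\end{lemma}

\begin{proof}
Choose a closed disk in a margin of each $L_e$, $e \neq e_0$. For each $W$, let $B_W$ be the pullback of the appropriate disk to the parent of $W$. A lens has at most one terminal child, so the sets $B_W \subset Z$ are disjoint.

The closure of $W$ meets the boundary of an ancestor only if the two share a tip. If $W$ shares a tip with $j$ successive ancestors, then $j+1$ successive iterates of this tip lie in $P$, and the last one is $\pm a'$. They are distinct, since $a$ is not periodic. Hence, if $W$ has depth at least $N:=\#P$, it is compactly contained in its ancestor $N$ generations back. Similarly every $W$ is compactly contained in $A$, because the orbit of $a$ avoids $\pm a'$.

An iterate of $f$ maps that ancestor conformally onto some $L_e$, and sends $(W,B_W)$ to one of finitely many pairs. By the Schwarz lemma and the Koebe theorem there is a constant $C$ such that, in the hyperbolic metric of $A$, we have $\diam(W \cup B_W) \leq C$ and $B_W$ contains a disk of radius $\diam(W \cup B_W)/C$. Both properties survive applying $\psi$, with a different $C$.

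Consider a hyperbolic disk of radius $1$ in $D$. Either $\psi(Z)$ covers half of it, or the sets $\psi(W)$ do. In the second case the corresponding sets $\psi(B_W)$ have total area bounded below, and they lie in the concentric disk of radius $C+1$. Thus $\psi(Z)$ fills a definite proportion of every disk of radius $C+1$. By Luecking's theorem \cite{Lu}, a set with this property carries a definite proportion of $\int_D|q|$ for every $q \in Q(D)$.
\end{proof}

\subsection{Moving the parameter}

Let $\Lambda$ be the Jordan domain in the parameter plane bounded by $m_a$ and the roof of height $\eta$ over $I$. It contains $m$ and $m_b$, and $\M \cap \partial \Lambda=\{m_a\}$. Set
$$E:=\{z \notin K \ : \ f^n(z) \notin A \text{ for all } n \geq 1\}.$$
This set is forward invariant. It contains $R$, the roof of $A$, and the roofs of all lenses.

\begin{lemma} \label{L:motion}
There is a holomorphic motion $h_c$ of $\C$ over $\Lambda$, based at $m$, which on $\overline{E}$ preserves heights and satisfies $f_c \circ h_c=h_c \circ f$. If $z \in E$ and the height of $c$ is less than twice that of $z$, then $h_c(z)$ has the same coordinates as $z$.
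\end{lemma}

\begin{proof}
For points of height at least $\eta$, use $\phi_c^{-1}\circ\phi_m$. Suppose the motion of $f(z)$ has been defined, where $z \in E$. If $h_c(f(z))=c$ for some $c \in \Lambda$, then $c$ has the coordinates of $f(z)$. So $f(z) \in A$, which is excluded. Hence we can define $h_c(z)$ as a holomorphic branch of $\sqrt{h_c(f(z))-c}$. The last assertion follows by analytic continuation from $m$, since the sublevel sets of the height in $\Lambda$ are connected.

Injectivity follows inductively, because $h_c(-z)=-h_c(z) \neq 0$. Now extend by (F5). The identities pass to $\overline{E}$ by continuity.
\end{proof}

In particular $h_c(\overline{E}\cap K) \subset \partial K_c$. Moreover, for $z \in E \cap A$ we have $h_c(z)=c$ exactly when $c$ has the coordinates of $z$.

By the argument principle, $f_c:h_c(L_{e_0}) \to h_c(A)$ is proper of degree two, so $c \in h_c(A)$. For $W$ of depth $n$, the map $G_c:=f_c^{n+1}:h_c(W) \to h_c(A)$ is again a first return, and a double cover branched over $c$.

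\section{The deformation space} \label{S:def}

\subsection{Marked systems}

\begin{definition}
A \emph{marked system} $(\psi,g,\hat v)$ consists of a quasiconformal homeomorphism $\psi:A \to D$ onto a Jordan domain, a point $\hat v \in D$, and holomorphic double covers $g:\psi(W) \to D$ branched over $\hat v$, such that $g \circ \psi=\psi \circ G$ on each $\partial W$. We identify two systems if a conformal map matches their points $\hat v$ and their maps $\psi$ on $Z \cup \partial A$. Such a map necessarily conjugates the maps $g$.
\end{definition}

Let $\mathcal{D}$ be the set of marked systems, and $\mathcal{B}$ the open unit ball of $L^\infty(Z)$. The Beltrami coefficient of $\psi$ on $Z$ gives a projection $\mathcal{D} \to \mathcal{B}$.

\begin{lemma} \label{L:smooth}
The set $\mathcal{D}$ is a complex Banach manifold, and $\mathcal{D} \to \mathcal{B}$ is a holomorphic submersion. Its fibres are Riemann surfaces with no compact component. The map $c \mapsto (h_c,G_c,c)$ from $\Lambda$ to $\mathcal{D}$ is holomorphic.
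\end{lemma}

\begin{proof}
Let $\mathcal{T}$ be the Teichm\"uller space of $A$. It consists of quasiconformal maps $w:A \to D$, two of which are equivalent if they agree on $\partial A$ up to a conformal map. Define $\mathcal{T}_v$ in the same way using $\partial A \cup \{v\}$, and let $\pi:\mathcal{T}_v \to \mathcal{T}$ be the forgetful map. Both spaces are biholomorphic to bounded domains in Banach spaces. Their tangent spaces at $[w]$ are the duals of $Q(D)$ and $Q(D \setminus \{w(v)\})$ \cite{GL}.

Given a marked system, choose a quasiconformal $w:A \to D$ with $w=\psi$ on $\partial A$ and $w(v)=\hat v$. Let $w^\sharp$ be equal to $\psi$ on $Z$. On each $W$, let it be the solution of $g \circ w^\sharp=w \circ G$ which agrees with $\psi$ on $\partial W$. This is a homeomorphism because $\diam W \to 0$, and it is quasiconformal by (F6).

For $\nu \in \mathcal{B}$ and $[w] \in \mathcal{T}_v$, let $\sigma(\nu,[w]) \in \mathcal{T}$ be the class of the Beltrami coefficient which equals $\nu$ on $Z$ and $G^*\mu_w$ on $\bigcup W$. To see that this is well defined, suppose $w$ is replaced by $w \circ k$, with $k$ the identity on $\partial A \cup \{v\}$. Then the coefficient is pulled back by $k^\sharp$, formed for the system $(\mathrm{id},G,v)$, and $k^\sharp$ is the identity on $\partial A$. The map $\sigma$ is holomorphic, since it is induced by a linear map of Beltrami coefficients.

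A marked system determines a pair $(\nu,[w])$, and $\sigma(\nu,[w])=[w^\sharp]=\pi([w])$. Conversely, suppose $\sigma(\nu,[w])=\pi([w])$. Then the coefficient defining $\sigma$ belongs to a unique map $\psi$ with $\psi=w$ on $\partial A$. The triple $(\psi,\,w \circ G \circ \psi^{-1},\,w(v))$ is the unique marked system which yields this pair. So
$$\mathcal{D}=\{(\nu,t) \in \mathcal{B} \times \mathcal{T}_v \ : \ \sigma(\nu,t)=\pi(t)\}.$$

At a point of $\mathcal{D}$, the derivative of $\pi-\sigma$ with respect to $t$ is the adjoint of
$$i-g_*:Q(D) \to Q(D \setminus \{\hat v\}),$$
where $i$ is the inclusion and $g_*$ is the pushforward from $\psi(\bigcup W)$. The map $i$ is an isometry onto a subspace of codimension one, and $\|g_*\|<1$ by Lemma \ref{L:thick}. Thus $i-sg_*$ is bounded below for all $s \in [0,1]$. By constancy of the index, the range of $i-g_*$ has codimension one. Its adjoint is therefore onto, with one-dimensional kernel, and the implicit function theorem applies. The fibres lie in the bounded domain $\mathcal{T}_v$, so they have no compact component.

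Finally, move $\partial A$ by $h_c$ and send $v$ to $c$. This is a holomorphic motion, and its extension $w_c$ represents the point of $\mathcal{T}_v$ associated to $(h_c,G_c,c)$. The Beltrami coefficients of $h_c$ and $w_c$ are holomorphic in $c$.
\end{proof}

\subsection{Holonomy}

Let $(\psi,g,\hat v)$ be a marked system and $\nu \in \mathcal{B}$. Transport the conformal structure $\nu$ to $\psi(Z)$, and pull it back by the iterates of $g$. On the set $K(g)$ of points which never reach $\psi(Z)$, keep the standard structure. If $\varphi$ uniformizes the result, then $(\varphi \circ \psi,\ \varphi \circ g \circ \varphi^{-1},\ \varphi(\hat v))$ is a marked system over $\nu$.

As $\nu$ varies we get a holomorphic section of $\mathcal{D} \to \mathcal{B}$, which we call a \emph{leaf}. The leaves partition $\mathcal{D}$. Along a leaf, the Teichm\"uller distance is at most the distance between the structures $\nu$.

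Let $\nu_* \in \mathcal{B}$ be a structure for which $r$ is anticonformal on $Z$. To construct it, take the standard structure on one margin of each pair, and its image under $r$ on the other; the rest of $Z$ has zero area. Let $S$ be the fibre over $\nu_*$. Define
$$\chi:\Lambda \to S$$
by letting $\chi(c)$ be the point of $S$ on the leaf through $(h_c,G_c,c)$.

\begin{lemma} \label{L:chi}
Near each point, $\chi$ is a quasiconformal homeomorphism followed by a non-constant holomorphic map.
\end{lemma}

\begin{proof}
Near any point, $\mathcal{D}$ is the product of a ball in $\mathcal{B}$ and a disk. By the bound on the Teichm\"uller distance, the leaves through nearby points stay in this chart over a smaller ball. They are disjoint holomorphic graphs, so they form a holomorphic motion. Hence sliding along leaves between nearby fibres is locally quasiconformal. Covering a segment in $\mathcal{B}$ by finitely many such steps gives the same conclusion for any two fibres.

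Fix $c_0 \in \Lambda$. In a product chart, write $(h_c,G_c,c)=(\nu_c,u(c))$. Restrict the above motion to the holomorphic curve $\nu_c$. By (F5), sliding $(\nu_c,u(c))$ to the fibre over $\nu_{c_0}$ is a quasiregular or constant function of $c$ near $c_0$. The same is then true of $\chi$.

Since $\Lambda$ is connected, it remains to see that $\chi$ is not globally constant. For $z \in R$, the condition $\hat v=\psi(z)$ is constant on leaves. It holds for exactly one parameter in $\Lambda$, the one with the coordinates of $z$.
\end{proof}

\subsection{The real locus}

Composing $\psi$ with $r$ on the right and with complex conjugation on the left, and conjugating $g$ and $\hat v$, gives a new marked system by Lemma \ref{L:reflection}. This defines an involution $\iota$ of $S$. On $\mathcal{T}_v$ it is induced by $w \mapsto \overline{w} \circ r'$, where $r'$ is any orientation reversing quasiconformal map of $A$ which fixes $v$ and equals $r$ on $\partial A$. So $\iota$ is antiholomorphic.

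A system is fixed by $\iota$ exactly when there is an anticonformal $\rho:D \to D$ such that
\begin{equation} \label{E:rho}
\rho \circ \psi=\psi \circ r \ \text{ on } Z \cup \partial A, \qquad \rho(\hat v)=\hat v.
\end{equation}
Then $\rho$ is an involution, and it commutes with $g$. Define the \emph{real locus}
$$\Gamma:=\chi^{-1}(\Fix \iota).$$
It is closed in $\Lambda$. By Lemma \ref{L:chi}, it is locally a quasiconformal image of a star $\{z: z^k \in \R\}$. Thus it is a locally finite graph without free ends, and each arc in it is locally a quasiarc. Let $R_\M \subset \Lambda$ be the parameter segment with the same coordinates as $R$.

\begin{lemma} \label{L:locus}
\begin{enumerate}
\item $\Gamma$ contains no Jordan curve.
\item $\Gamma \setminus \M=R_\M$.
\item If $c \in \Gamma \cap \M$, then either the $G_c$-orbit of $c$ is infinite and lies in an arc which has $c$ as an endpoint, or $c \in \partial K_c$ and $c$ returns to $h_c(A)$ only finitely often.
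\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise some component $\Omega$ of $\Lambda \setminus \Gamma$ is relatively compact in $\Lambda$. The map $\chi:\Omega \to S \setminus \Fix\iota$ is open and proper. So its image is a component $S'$ of $S \setminus \Fix\iota$, with compact closure. Then $\overline{S'} \cup \iota(\overline{S'})$ is open and compact in $S$, contrary to Lemma \ref{L:smooth}.

(2), (3) Write $\chi(c)=(\psi,g,\hat v)$. First let $c \in R_\M$, so that $\hat v \in \psi(R)$. The map $\rho_0:=\psi \circ r \circ \psi^{-1}$ fixes $\hat v$ and is anticonformal on $\psi(Z)$. Let $\rho_{n+1}$ be equal to $\rho_0$ on $\psi(Z)$, and on each $\psi(W)$ to the lift of $\rho_n$ with the same boundary values as $\rho_0$. These maps all fix $\hat v$, and they are uniformly quasiconformal. Moreover $\rho_n$ is anticonformal almost everywhere on the points which reach $\psi(Z)$ within $n$ steps. The set $K(g)$ has zero area, being a quasiconformal image of a subset of the hyperbolic Cantor set $K_c$. So a limit of the $\rho_n$ is anticonformal and satisfies \eqref{E:rho}. Thus $c \in \Gamma$.

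Now let $c \in \Gamma$. The fixed set of $\rho$ is an arc across $D$, which starts at $\psi(a)$, ends with $\psi(R)$, and contains $\hat v$. If $\hat v \in \psi(R)$, then $c \in R_\M$. Otherwise $\hat v$ lies in the initial part $\ell=(\psi(a),\psi(b)]$ of this arc.

The restriction of $\rho$ to $\psi(W)$ is an anticonformal involution. Hence $\ell \cap \psi(W)$ is an arc which joins the two tips and passes through the critical point. The map $g$ folds it onto $(\psi(a),\hat v] \subset \ell$. So the orbit of $\hat v$ stays in $(\psi(a),\hat v]$ for as long as it is defined. If it is defined forever, we have the first alternative of (3). If not, it reaches a point $\psi(z)$, where $z \in Z \setminus R$ is fixed by $r$. By Lemma \ref{L:reflection} we have $z \in \overline{E} \cap K$. Then the orbit of $c$ reaches $h_c(z) \in \partial K_c$, and never returns to $h_c(A)$ afterwards. In both cases $c \in \M$.
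\end{proof}

\begin{proof}[Proof of Proposition \ref{P:frame}]
The segment $R_\M$ lands at $m_b$, so $m_b \in \Gamma$. Leave $m_b$ along a branch of $\Gamma$ other than $R_\M$, and keep going. Since $\Gamma$ has no loops and no free ends, we obtain a simple path which avoids $R_\M$ and eventually leaves every compact subset of $\Lambda$. By Lemma \ref{L:locus} it lies in $\M$, so it converges to $m_a$. This gives an arc $\gamma \subset \M$ from $m_b$ to $m_a$, which is locally a quasiarc except perhaps at $m_a$.

We show that $\gamma$ is regular. Let $H$ be a hyperbolic component. The set $\gamma \cap \overline{H}$ is connected. Otherwise a subarc of $\gamma$ and an arc in $H$ would surround part of $\partial H \subset \partial\M$, which is impossible since $\M$ is full.

Let $c \in \gamma \cap H$. By Lemma \ref{L:locus}(3), the $G_c$-orbit of $c$ is infinite. The curves $h_c(\partial W)$ and $h_c(\partial A)$ avoid the interior of $K_c$. So the Fatou component $U$ of $c$ lies in $K(G_c)$, and its first return map is an iterate of $G_c$. The conjugacy between $G_c$ and $g$ is conformal on $U$. The involution $\rho$ preserves $K(g)$ and fixes $\hat v$, so it preserves the image of $U$ and commutes with the return map. Therefore the attracting multiplier is real.

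Next, $\gamma$ contains no subarc of $\partial H$. Such a subarc would contain a parameter $c$ with a Siegel cycle of bounded type. Then $c$ lies on a Jordan curve on which its returns are dense, by \cite{Zh}. The returns to $h_c(A)$ would thus accumulate on an open arc through $c$, contrary to Lemma \ref{L:locus}(3).

It follows that $\gamma \cap \overline{H}$ is a point, or lies in the closed diameter of $H$ on which the multiplier is real. So $\gamma$ is regular. As $\gamma \setminus \{m_a\}$ lies in a subwake of $m_a$, the union $V_{m_a} \cup \gamma$ is a regular arc. By Theorem \ref{T:veins} it is $V_{m_b}$.
\end{proof}

\subsection{Proof of Theorem \ref{T:quasi}}

\begin{lemma} \label{L:junction}
If $m$ is a Misiurewicz parameter and $m \prec c$, then $V_c$ is a quasiarc near $m$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:frames}(2), there is a frame for $m$ such that $m_b$ and $c$ lie in the same subwake of $m$. By (F2), the veins $V_c$ and $V_{m_b}$ have a common initial arc which contains $m$ in its interior. Since $m_a \prec m$, Proposition \ref{P:frame} applies at $m$.
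\end{proof}

\begin{proof}[Proof of Theorem \ref{T:quasi}]
We first treat the dyadic tips $c_\theta$, by induction on complexity. For $\theta=1/2$ the vein is $[-2,0]$. Let $\theta$ have complexity at least $2$. For each non-zero $\theta'$ of smaller complexity, (F2) gives a parameter which has $c_\theta$ and $c_{\theta'}$ in distinct subwakes. Let $w$ be the last of these finitely many parameters on $V_{c_\theta}$. By induction $V_w$ is a quasiarc, or a point. The subwake of $w$ containing $c_\theta$ contains no angle of smaller complexity, so $\theta$ is its pseudocenter.

We claim that $\theta$ is the pseudocenter of a subwake of a Misiurewicz point $m_0$ such that $V_{m_0}$ is a quasiarc. If $w$ is a Misiurewicz point, take $m_0=w$. Otherwise $w$ is a center, and the subwake is the wake of a satellite $H$. Let $m_0$ be the tuning of $-2$ by $H$. Then $V_{m_0}$ consists of $V_w$, two internal rays leading to the center of $H$, and the tuned image of $[-2,0]$. The last piece is a quasiarc by (F4). At the junctions the pieces are analytic and meet at non-zero angles, so $V_{m_0}$ is a quasiarc.

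Write the root angles of $H$ as $.\overline{\mathbf{A}}<.\overline{\mathbf{B}}$, and let $\mathbf{C}$ be the longest common prefix of the words $\mathbf{A}$ and $\mathbf{B}$. Then $\theta=.\mathbf{C}1$, which lies between the angles $.\mathbf{A}\overline{\mathbf{B}}$ and $.\mathbf{B}\overline{\mathbf{A}}$ of $m_0$. So $\theta$ lies in a subwake of $m_0$, and is its pseudocenter. This proves the claim.

By Lemma \ref{L:frames}(1) and Proposition \ref{P:frame}, the vein $V_{c_\theta}$ is locally a quasiarc beyond $m_0$. By Lemma \ref{L:junction} it is one near $m_0$ as well. This completes the induction.

Now let $c$ be any postcritically finite parameter. If it has a subwake, then $V_c$ is contained in the vein of a dyadic tip. Otherwise $c$ is a Misiurewicz point, and we take a frame for $c$ with $b=v$. The vein $V_{m_a}$ is a quasiarc by the previous case. Proposition \ref{P:frame} and Lemma \ref{L:junction} cover the rest of $V_c$.
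\end{proof}

\section{Non-real veins are fractal} \label{S:dim}

We return to the Hubbard tree $T_0$, with the vertices of Section \ref{S:trees}. Theorem \ref{T:dim} will follow from a statement in the dynamical plane.

\begin{proposition} \label{P:repeller}
Let $m$ be a non-real Misiurewicz parameter. Then every arc in $T_0$ contains a compact set $Y$ with $\dim_H Y>1$, in which preperiodic points are dense, and whose forward orbit is compact and contains no vertex.
\end{proposition}

\subsection{Analytic arcs in Hubbard trees}

\begin{lemma} \label{L:analytic}
If an essential edge contains a regular analytic arc, then $m$ is real.
\end{lemma}

\begin{proof}
Let $J$ be such an arc, in the interior of the edge $e$. By $(*)$, the interior of $J$ contains disjoint cylinders $C_1,C_2$ which are mapped onto $e$ by the same iterate $F=f^n$. The pullbacks of $C_1$ into itself shrink to a repelling fixed point $p$ of $F$. Let $\lambda$ be its multiplier. Let $\Psi$ be the entire function with $\Psi(\lambda t)=F(\Psi(t))$, $\Psi(0)=p$, and $\Psi'(0) \neq 0$ tangent to $J$.

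An analytic arc through $0$ which is invariant under $t \mapsto \lambda t$ is straight. So $\lambda$ is real and $\Psi(\R) \subset T_0$. The preimage of $p$ in $C_2$ has a backward orbit in $J$ converging to $p$. Hence $\Psi(t_0)=p$ for some real $t_0 \neq 0$.

Put $\Psi^*(t):=\overline{\Psi(\bar t)}$, which satisfies the same equation for $F^*:=f_{\bar m}^n$. Near $p$, the arc $J$ is given by $\bar z=s(z)$ with $s$ holomorphic. Therefore $\Psi^*=s \circ \Psi$ near both $0$ and $t_0$.

For $t \in \C$, let $\Pi(t)$ be the irreducible germ of curve in $\C^2$ parametrized by $(\Psi,\Psi^*)$ near $t$. With their normalization charts, these germs form a Riemann surface $\Sigma$, and $\Pi:\C \to \Sigma$ is holomorphic and onto. We can write $\Psi=u \circ \Pi$ and $\Psi^*=u^* \circ \Pi$. Since $u$ is non-constant, $\Sigma$ is not compact, so it is $\C$ or $\C^*$. The map $(F,F^*)$ acts on germs by a holomorphic map $g$ of $\Sigma$, and
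$$g(\Pi(t))=\Pi(\lambda t), \qquad u \circ g=F \circ u, \qquad u^* \circ g=F^* \circ u^*.$$
We have $\Pi(t_0)=\Pi(0)$. If $g$ were injective, then $\Pi(t_0/\lambda^j)=\Pi(0)$ for all $j$, which is absurd. So $g$ is not injective.

We need two observations. First, suppose $u \circ g=F \circ u$ with $u,g$ entire and $u$ non-constant. Then $g$ is a polynomial. Indeed, for large $\varrho$ the maximum moduli satisfy P\'olya's inequality $M(\varrho,u \circ g) \geq M(\epsilon M(\varrho/2,g),u)$, with a constant $\epsilon>0$. For transcendental $g$, the convexity of $\log M$ in $\log \varrho$ then gives $\log M(\varrho,u \circ g)/\log M(\varrho,u) \to \infty$. But this ratio tends to $\deg F$.

Second, $u^{-1}(K)$ is closed and completely invariant under $g$, and it cannot contain the boundary of a relatively compact domain in $\Sigma$. This follows from the maximum principle, since $K$ is full and has empty interior.

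Suppose $\Sigma=\C^*$. By the first observation, a lift of $g$ through the exponential is a polynomial. It must be affine, as it respects translation by $2\pi i$. So $g(z)=\alpha z^k$ with $|k| \geq 2$. By complete invariance $u^{-1}(K)$ is a union of concentric circles, and by the second observation it is a single circle. As $u$ omits at most one value, $K$ is the analytic image of a circle, hence a finite graph. It then has no branch point, since a branch point would have infinitely many preimages. So $K$ is an arc, and $m=-2$.

Suppose $\Sigma=\C$, so that $g$ is a polynomial of degree at least two. If $u^{-1}(K)$ contained a point near $\infty$, then by complete invariance it would contain the whole equipotential of $g$ through that point. So $u^{-1}(K)$ is bounded, and $u$ is a polynomial by Picard's theorem. Complex conjugation of $t$ induces an antiholomorphic involution $\tau$ of $\Sigma$ with $u^*=\overline{u \circ \tau}$. Thus $u^*$ is a polynomial of the same degree as $u$.

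The Green functions of $f_m$ and $f_{\bar m}$ now pull back under $u$ and $u^*$ to the same multiple of the Green function of $g$. Hence $\phi_m \circ u=\zeta\,\phi_{\bar m} \circ u^*$ near $\infty$, with $|\zeta|=1$. Recall that
$$\phi_c(z)=z\Big(1+\frac{c}{2z^2}+\frac{2c-c^2}{8z^4}+\cdots\Big).$$
The polynomial $u-\zeta u^*$ therefore tends to $0$ at $\infty$, so it vanishes, and $\phi_m(\zeta z)=\zeta\phi_{\bar m}(z)$. Comparing coefficients gives $m\zeta^{-2}=\bar m$, and then $m\zeta^{-4}=\bar m$. So $\zeta^2=1$ and $m=\bar m$.
\end{proof}

\subsection{Proof of Proposition \ref{P:repeller}}

Fix a class of edges, and an interior point $z_e$ of each edge $e$ in it. Let $C$ be a cylinder of level $n$ in this class which maps onto $e$. Let $\delta_C$ be the reciprocal of $|(f^n)'|$ at the preimage of $z_e$ in $C$. We claim that
\begin{equation} \label{E:diam}
\diam C \leq \mathrm{const}\cdot \delta_C .
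\end{equation}
Indeed, each half of $e$ has a Jordan neighborhood containing no postcritical point except perhaps its vertex. Since $0$ is not periodic, every pullback of this neighborhood covers it with degree at most two, branched only over that vertex. After a Riemann map sending the vertex to $0$, the inverse is a univalent function of $z$ or of $\sqrt z$. The Koebe theorem gives \eqref{E:diam}.

Let $s_n$ be the sum of $\delta_C$ over the cylinders of level $n$ in the class. We show that $s_n \to \infty$. Otherwise, by \eqref{E:diam}, the edges of the class have finite length. Choose a point $z$ on one of them at which the edge has a tangent, and whose orbit avoids the vertices. The vertices are eventually mapped to repelling cycles, so some subsequence $f^{n_j}(z)$ converges to an interior point $w$ of an edge.

Let $g_j$ be the inverse branch of $f^{n_j}$, on a fixed disk around $w$, which sends $f^{n_j}(z)$ to $z$. A subsequence of $(g_j-z)/g_j'(w)$ converges to a univalent map. Each $g_j$ sends a fixed subarc around $w$ into the edge through $z$. Because of the tangent at $z$, the limit sends this subarc into a line. So the subarc is analytic, and Lemma \ref{L:analytic} gives a contradiction.

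Thus there are edges $e,e'$ in the class such that the sum of $\delta_C$ over the level $n$ cylinders $C \subset e'$ mapping onto $e$ is unbounded in $n$. Let $\Delta$ be a disk centered at $z_e$ such that $2\Delta$ contains no vertex. In the component of $e \cap \frac12\Delta$ through $z_e$, fix a cylinder $C_0$ of some level $k$ which maps onto $e'$. Pull the cylinders $C$ back into $C_0$. This decreases $\delta_C$ by at most a fixed factor, since $f'$ is bounded on $K$.

For a suitable large $n$ we obtain distinct univalent branches $g_1,\dots,g_l$ of $f^{-(n+k)}$ on $2\Delta$ with
$$g_i(\overline\Delta) \subset \Delta, \qquad g_i(C_0) \subset C_0, \qquad \sum_i \inf_\Delta|g_i'|>1 .$$
Their images are disjoint. The limit set of this iterated function system lies in $C_0$, and has dimension greater than $1$ by Bowen's formula. It is invariant under $f^{n+k}$, its periodic points are dense, and its orbit contains no vertex. Finally, every arc in $T_0$ contains a cylinder which maps onto such an edge $e$, for some class. Take for $Y$ the pullback of the limit set to this cylinder. \qed

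\subsection{Transfer to the parameter plane}

\begin{proof}[Proof of Theorem \ref{T:dim}]
Choose $c' \in X \setminus \{m\}$, and separate it from $m$ by a curve as in (F3). The two angles of this curve lie in the same interval $J$ between consecutive angles of $m$. Suppose two parameter rays with angles in $J$, close to its two ends, land together at a point close to $m$. Then they also separate $m$ from $c'$, so their landing point belongs to $X$.

Let $B$ be the branch at $v$ with interval $J$. Take $T$ and $b$ as in Lemma \ref{L:frames}(2), with $b=v$ if $0 \in B$, and $b \in B$ otherwise. Then $T \cap \overline B$ contains a short arc $\ell$ ending at $v$, which some iterate of $f$ maps onto an arc of $T_0$ ending at a repelling periodic point. Choose $Y$ in the latter arc by Proposition \ref{P:repeller}, close to the periodic point. Pull it back towards the periodic point, and then along the orbit of $v$. This gives conformal copies $Y_j \subset \ell$ of $Y$ which converge to $v$.

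The sets $f^i(Y_j)$ with $i \geq 1$ lie in $T \setminus (v,b]$. They stay a definite distance away from $v$, since they follow the orbit of $f(v)$ until they reach $Y$. So we can complete the frame with $a$ so close to $v$ that they all avoid $(a,b]$. Then all the rays landing on the sets $Y_j$ belong to $E$.

Let $h_c$ be the motion of Lemma \ref{L:motion}, and set $\xi(c):=h_c^{-1}(c)$. Then $\xi(m)=v$, and $\xi$ is not constant because it maps $R_\M$ onto $R$. By (F5), it is open, and it is $k$-quasiregular on a neighborhood $N$ of $m$. We choose $N$ so small that $k<\dim_H Y$. For large $j$ we have $Y_j \subset \xi(N)$. Since $\xi$ is locally H\"older of exponent $1/k$ on $N$,
$$\dim_H\big(N \cap \xi^{-1}(Y_j)\big) \geq \dim_H(Y)/k>1 .$$

Let $c \in N$ be such that $z=\xi(c)$ is a preperiodic point of $Y_j$. Then $c=h_c(z)$ is preperiodic under $f_c$ and lies in $\partial K_c$, so $c$ is a Misiurewicz parameter. By Lemma \ref{L:motion} and (F1), the parameter rays with the angles of $z$ land at $c$. As $z$ is an interior point of $\ell$ near $v$, two of these angles lie in $J$ close to its ends. Hence $c \in X$, provided $N$ is small and $j$ is large. Such parameters are dense in $N \cap \xi^{-1}(Y_j)$, because $\xi$ is open. Since $X$ is closed, it contains this whole set.
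\end{proof}

\begin{proof}[Proof of Corollary \ref{C:dichotomy}]
Quasiarcs have dimension less than $2$ \cite{GV}. By Theorems \ref{T:quasi} and \ref{T:dim}, it suffices to show that a vein which is not of the first kind contains a non-real Misiurewicz point. This is clear if $c$ is a Misiurewicz point, so let $c$ be a center.

Passing repeatedly from a satellite to its parent, we reach a primitive component $H$, with center $w$. Then $V_c$ is $V_w$ followed by finitely many internal rays. If $w$ is real, the vein is of the first kind.

Otherwise the root of $H$ is not real, and it lies on the boundary of no other hyperbolic component. By Theorem \ref{T:veins}, the vein $V_w$ meets infinitely many components just before this root. Choose one, $H'$, whose period exceeds that of $H$, and such that $V_w$ avoids $\R$ between $H'$ and the root of $H$. The small copy of $\M$ centered at $H'$ does not contain $w$. It is attached to the rest of $\M$ only at its root and at Misiurewicz points \cite{S2}. The vein enters it through the root, so it leaves through a Misiurewicz point, which is not real.
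\end{proof}

\end{document}
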